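\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\gm}{g_{\mathrm{Min}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness for the Lorentzian Calder\'on problem by layer stripping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the semiglobal uniqueness theorem of Oksanen, Rakesh and Salo for the Lorentzian Calder\'on problem, and of its formally determined version. The proof needs no smallness: two globally hyperbolic metrics that are Minkowski outside a compact domain, and have the same Cauchy data on its boundary, are isometric. We extend an isometry from the future to the past. Each step is local, and uses only the first arriving fronts of finitely many distorted plane waves and the classical energy identity.
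\end{abstract}

\maketitle

\section{Introduction}

The Lorentzian Calder\'on problem asks whether a spacetime metric is determined, up to a change of coordinates, by the boundary values of solutions to its wave equation. It is the hyperbolic counterpart of the anisotropic Calder\'on problem \cite{LU89}. Oksanen, Rakesh and Salo \cite{ORS26} proved uniqueness for two compactly supported perturbations of the Minkowski metric $\gm$, provided that one of them is small in $C^2$.

We simplify their proof by comparing the metrics near a single point, the latest one at which they may differ. Near a given point the first arriving wave front is smooth for almost every incident direction, whatever the metric. The global control of wave fronts thus becomes unnecessary, and so does the smallness assumption.

\subsection{Statement of the results}

Throughout, $n\ge2$, points of $\R^{1+n}$ are written $z=(t,x)$, metrics are smooth with signature $(-,+,\dots,+)$, and $\Box_g=\dv_g\nabla$. For a compact domain $M_0$ with piecewise smooth boundary, let
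\[
C_g^{\mathrm{Hyp}}=\{(u|_{\p M_0},\p_\nu u|_{\p M_0}) : u\in C^\infty(M_0),\ \Box_gu=0\},
\]
where $\nu$ is the Euclidean unit normal. (Any other fixed transversal gives equivalent data.)

\begin{Theorem}\label{thm_cauchy}
Let $M_0\subset\R^{1+n}$ be a compact domain with piecewise smooth boundary and connected complement. Let $g,g'$ be globally hyperbolic metrics in $\R^{1+n}$ that equal $\gm$ outside $M_0$. If $C_g^{\mathrm{Hyp}}=C_{g'}^{\mathrm{Hyp}}$, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $\R^{1+n}$ with $\Psi=\id$ outside $M_0$.
\end{Theorem}

When $M_0$ is a cylinder, this is the semiglobal theorem \cite[Theorem 1.2]{ORS26} without its smallness hypothesis. It also contains the local theorem \cite[Theorem 1.1]{ORS26}, since the metrics there, extended by $\gm$, are globally hyperbolic (see Appendix \ref{app}).

As in \cite{ORS26}, we deduce this from a result on a formally determined problem. Let $B\subset\R^n$ be the open unit ball, let $M=[-T,T]\times\overline B$, and consider metrics for which
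\begin{gather}
g=\gm\text{ outside }M,\label{as1}\\
(\R^{1+n},g)\text{ is globally hyperbolic.}\label{as2}
\end{gather}
We take $\p_t$ to be future-directed outside $M$. For $\omega\in S^{n-1}$ put $\ell_\omega=t-x\cdot\omega$ and $N_\omega=(1,\omega)$. With $H$ the Heaviside function, the \emph{distorted plane wave} $U_{\omega,s}$ is defined by
\[
\Box_gU_{\omega,s}=0,\qquad U_{\omega,s}=H(\ell_\omega-s)\ \text{ for }t<-T.
\]
For a finite set $\Omega\subset S^{n-1}$, the data $\mathcal F_{\Omega,T}(g)$ are the traces of $U_{\omega,s}$ on $(-T-2,T+2)\times\p B$, for $\omega\in\Omega$ and $|s|\le T+1$.

A \emph{ray} in direction $\omega$ is a null geodesic that equals $y+rN_\omega$ for $r\ll0$, for some $y\in\R^{1+n}$. Its \emph{delay} is $\ell_\omega(y)$. We denote its value at $r=0$ by $\Gamma_\omega(y)$, so that $\Gamma_\omega$ is a smooth map and the ray is $r\mapsto\Gamma_\omega(y+rN_\omega)$. Let $\varphi_\omega(z)$ be the largest delay of a ray through $z$; it exists by Lemma \ref{lem_leading}. A ray through $z$ with this delay is \emph{leading} at $z$.

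\begin{Definition}
The direction $\omega$ is \emph{regular at $z$} if there is exactly one $y$ with $\Gamma_\omega(y)=z$ and $\ell_\omega(y)=\varphi_\omega(z)$, and $d\Gamma_\omega(y)$ is invertible.
\end{Definition}

Rays with smaller delay may cross or focus at $z$. We will see that $\varphi_\omega$ is a smooth solution of the eikonal equation near any point where $\omega$ is regular. Primes denote objects associated with $g'$.

\begin{Theorem}\label{thm_main}
Let $g,g'$ satisfy \eqref{as1}--\eqref{as2}, and let $\Omega\subset S^{n-1}$ be finite. Assume that for every $z\in M$
\begin{equation}\label{span}
\begin{gathered}
g'(z)\text{ and the tensors }(d\varphi'_\omega\otimes d\varphi'_\omega)(z),\text{ for those }\omega\in\Omega\\
\text{that are $g'$-regular at $z$, span the symmetric $2$-tensors at $z$.}
\end{gathered}
\end{equation}
If $\mathcal F_{\Omega,T}(g)=\mathcal F_{\Omega,T}(g')$, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $\R^{1+n}$ with $\Psi=\id$ outside $M$.
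\end{Theorem}

In \cite[Definition 3.1]{ORS26}, $g'$ is called \emph{simple in direction $\omega$} if $\Gamma'_\omega$ maps some open set $\mathcal U$ diffeomorphically onto a neighborhood of $[-T-2,T+2]\times\overline B$. The eikonal solution used there is $\ell_\omega\circ(\Gamma'_\omega|_{\mathcal U})^{-1}$.

\begin{Proposition}\label{prop_directions}
Let $g'$ satisfy \eqref{as1}--\eqref{as2}.
\begin{enumerate}
\item[(a)] There is a finite set $\Omega$ such that \eqref{span} holds for all $z\in M$.
\item[(b)] If $g'$ is simple in direction $\omega$, then $\omega$ is regular at every point of $M$, and $\varphi'_\omega=\ell_\omega\circ(\Gamma'_\omega|_{\mathcal U})^{-1}$ near $M$.
\end{enumerate}
\end{Proposition}

By (a), every metric satisfying \eqref{as1}--\eqref{as2} is determined by finitely many directions. By (b), Theorem \ref{thm_main} contains the formally determined result \cite[Theorem 1.4]{ORS26}. That result assumes simplicity, the spanning condition, and that $n+1$ eikonal solutions form global coordinates. We do not need the last hypothesis.

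\subsection{Previous literature}

Coefficients that are independent of time, or analytic in time, can be recovered by the Boundary Control method \cite{Bel87,Esk07}. See \cite{CJLT26} for separable wave speeds. With smooth time dependence, a potential on a known spacetime is determined under curvature bounds \cite{AFO22}, or if the spacetime is foliated by smooth null cones \cite{FO26}. Rigidity of the Minkowski metric was proved in \cite{ORS24}. On noncompact domains uniqueness can fail \cite{OS26}.

The closest work is \cite{ORS26}. From it we take the distorted plane waves, the use of eikonal solutions as coordinates, the spanning condition with its trace-free normalization, and the reductions between the different kinds of data. Estimating a wave on its front with a temporal weight, and then integrating over the delay, is an idea of Krishnan, Rakesh and Senapati \cite{KRS21}, who built on \cite{BK81,RS20}. Causal arguments for wave fronts appear in \cite{ORS24,ORS26}. Stepwise reconstruction using light rays before their cut points appears in \cite{KLU18} for nonlinear equations, and layer stripping is used for boundary rigidity in \cite{SUV21}. Progressing wave expansions \cite{Fri75}, the energy identity \cite[Section 24.1]{Hor}, Holmgren's convexification and the continuation of isometries along geodesics are classical.

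Our argument differs from \cite{ORS26} in three ways.
\begin{enumerate}
\item It is local. We never prove that $g$ is simple, so the scattering relation, propagation of singularities and degree theory are not used, and the gauge map is invertible from the outset. Sard's theorem replaces the perturbation analysis near $\gm$.
\item We write each wave as a function of $z$ and $\rho=\varphi_\omega(z)-s$. The fronts of both metrics then lie at $\rho=0$, and one absorption argument replaces the three rounds of estimates for the gauge defect, the conformal class and the conformal factor.
\item The weighted estimate is obtained from the energy identity, with no conjugation or commutator computation.
\end{enumerate}
No result of \cite{ORS24,ORS26} is used in the proofs.

\subsection{Organization of article}

Section \ref{sec_main} proves Theorem \ref{thm_main} from four propositions. These are established in Section \ref{sec_rays} (rays), Section \ref{sec_waves} (plane waves) and Section \ref{sec_energy} (the weighted estimate). Section \ref{sec_final} proves Proposition \ref{prop_directions} and Theorem \ref{thm_cauchy}. Appendix \ref{app} states the standard facts (A1)--(A5) that we quote.

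\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

In the first three propositions the metrics satisfy \eqref{as1}--\eqref{as2}. We omit the subscript $\omega$ when the direction is fixed. The first proposition says that the data determine the waves in the future.

\begin{Proposition}\label{prop_future}
If $\mathcal F_{\Omega,T}(g)=\mathcal F_{\Omega,T}(g')$, then $U_{\omega,s}=U'_{\omega,s}$ in $\{t>T\}$ for all $\omega\in\Omega$ and $s\in\R$.
\end{Proposition}

The second shows that regularity at a point can be recognized from its future. We write $z<z^+$ if a nonconstant future-directed causal curve runs from $z$ to $z^+$.

\begin{Proposition}\label{prop_rays}
The function $\varphi$ is upper semicontinuous, and nondecreasing along future-directed causal curves. If $z<z^+$ and $\varphi(z)=\varphi(z^+)$, then $\omega$ is regular at $z$. In $\{t<-T\}$ we have $\varphi=\ell$, and $\omega$ is regular there.
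\end{Proposition}

Next we describe the waves just behind their first arrival.

\begin{Definition}
A \emph{front} for $g$ near $p$ is a pair $(\varphi,v)$ with the following properties. The function $\varphi$ is smooth near $p$, and $Z=\nabla\varphi$ is nonzero, null and past-directed. The function $v(z,\rho)$ is $C^2$ for $z$ near $p$ and small $\rho\ge0$. With $L=2Z+\Box_g\varphi$ and $a=v(\,\cdot\,,0)$,
\begin{equation}\label{front}
(\Box_g+L\p_\rho)v=0,\qquad La=0,\qquad a>0.
\end{equation}
\end{Definition}

The first equation is the wave equation in the variables $(z,\rho)$. Indeed, since $g(d\varphi,d\varphi)=0$, any $C^2$ function $w(z,\rho)$ satisfies
\begin{equation}\label{chain}
\Box_g\big[w(z,\varphi(z)-s)\big]=\big[(\Box_g+L\p_\rho)w\big](z,\varphi(z)-s).
\end{equation}

\begin{Proposition}\label{prop_waves}
\leavevmode
\begin{enumerate}
\item[(a)] If $\omega$ is regular at $p$, then it is regular at all nearby points. Near $p$, the function $\varphi=\varphi_\omega$ is smooth and the integral curves of $-\nabla\varphi$ are leading rays. There is a front $(\varphi,v)$ such that
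\[
U_s(z)=v(z,\varphi(z)-s)\,H(\varphi(z)-s)\quad\text{for $(z,s)$ near $(p,\varphi(p))$.}
\]
\item[(b)] For every $z\in\R^{1+n}$ we have $\varphi(z)=\max\{s:z\in\supp U_s\}$.
\end{enumerate}
\end{Proposition}

The last ingredient is a local weighted estimate. Here $dV$ is the volume measure of $g$, and $dS$ is the measure on $\{\varphi=s\}$ defined by $dV=dS\,ds$. Pointwise norms are Euclidean.

\begin{Proposition}\label{prop_energy}
Let $g$ be a time-oriented Lorentzian metric in an open set $O$, and let $K\subset O$ be compact. Let $\psi,\varphi\in C^\infty(O)$, with $\nabla\psi$ timelike, $Z=\nabla\varphi$ nonzero and null, and both past-directed. Put $Q_s=\{\psi\ge0,\ \varphi\ge s\}$. There are $C,\sigma_0>0$ such that
\begin{multline*}
\sigma\int_{Q_s}e^{\sigma\psi}|dw|^2\,dV+\int_{Q_s\cap\{\varphi=s\}}e^{\sigma\psi}\big(w^2+(Zw)^2\big)\,dS\\
\le\frac C\sigma\int_{Q_s}e^{\sigma\psi}(\Box_gw)^2\,dV
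\end{multline*}
for all $\sigma\ge\sigma_0$, all $s\in\R$, and all real $w\in C^2(Q_s)$ vanishing outside $K$.
\end{Proposition}

We can now prove the key step, which is unique continuation of the metric towards the past. The idea is that in eikonal coordinates the coefficients of $\Box_g$ are determined, up to a common factor, by first derivatives of the fronts. The fronts therefore solve a closed hyperbolic system.

\begin{Proposition}\label{prop_local}
Let $g,g'$ be Lorentzian metrics near $p$. Let $\tau$ be a smooth function whose $g$-gradient is timelike and past-directed, and put $c=\tau(p)$. For $\omega$ in a finite set, let $(\varphi_\omega,v_\omega)$ and $(\varphi'_\omega,v'_\omega)$ be fronts near $p$ for $g$ and $g'$. Suppose that
\begin{enumerate}
\item[(i)] $g=g'$, $\varphi_\omega=\varphi'_\omega$ and $v_\omega=v'_\omega$ where $\tau\ge c$;
\item[(ii)] $g'$ and the $d\varphi'_\omega\otimes d\varphi'_\omega$ span the symmetric $2$-tensors at $p$;
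\item[(iii)] for some $\omega_0,\dots,\omega_n$ we have $\varphi_{\omega_j}=\varphi'_{\omega_j}=:z^j$, and $z^0,\dots,z^n$ are coordinates near $p$.
\end{enumerate}
Then $g=g'$ near $p$.
\end{Proposition}

\begin{proof}
We work in the coordinates $z^j$. Put $\kappa=g'_{jk}g^{jk}/(n+1)$, so that $\bar g^{jk}=g^{jk}-\kappa\,g'^{jk}$ is trace free with respect to $g'$, and write
\[
P=\Box_g-\kappa\Box_{g'}=\bar g^{jk}\p_j\p_k+\bar\theta^k\p_k.
\]
Let $\bar\varphi=\varphi-\varphi'$, $\bar v=v-v'$ and $\bar a=a-a'$. We bound all errors by
\[
E=\sum_\omega\big(|d\bar\varphi_\omega|+|\bar a_\omega|+|Z_\omega\bar a_\omega|\big).
\]

\emph{Step 1: pointwise bounds.} The two eikonal equations give
\[
\bar g(d\varphi',d\varphi')=g(d\varphi',d\varphi')-g(d\varphi,d\varphi)=O(E)
\]
for each $\omega$. Since $\bar g$ is trace free, (ii) implies $\bar g=O(E)$ near $p$. Hence $(Z-\kappa Z')^j=g^{jk}\p_k\bar\varphi+\bar g^{jk}\p_k\varphi'=O(E)$. The transport equations $La=L'a'=0$ now give
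\begin{equation}\label{q}
\begin{split}
\Box_g\varphi-\kappa\Box_{g'}\varphi'&=-2\Big(\frac{Za}{a}-\kappa\frac{Z'a'}{a'}\Big)\\
&=-2\Big(\frac{Z\bar a}{a}-\frac{\bar a\,Za'}{aa'}+\frac{(Z-\kappa Z')a'}{a'}\Big)=O(E).
\end{split}
\end{equation}
For $\omega=\omega_k$ the left side is $Pz^k=\bar\theta^k$, by (iii). Thus all coefficients of $P$ and of $L-\kappa L'$ are $O(E)$. By \eqref{q} and \eqref{front},
\begin{align}
\Box_g\bar\varphi&=(\Box_g\varphi-\kappa\Box_{g'}\varphi')-P\varphi'=O(E),\label{eq_phi}\\
(\Box_g+L\p_\rho)\bar v&=-Pv'-(L-\kappa L')\p_\rho v'=O(E),\label{eq_v}
\end{align}
uniformly for $0\le\rho\le\delta$, with $\delta>0$ small.

\emph{Step 2: absorption.} Let $\psi=\tau-c+\eps-|z-p|^2$. Choose a ball $O$ around $p$ in which the above holds, $\nabla\psi$ is timelike, and each $\varphi_\omega$ oscillates by less than $\delta$. For small $\eps>0$ the set $K=\{\psi\ge0,\ \tau\le c\}$ is compact in $O$, since $|z-p|^2\le\eps$ there. By (i), $\bar\varphi$ and $\bar v$ vanish in $\{\psi\ge0\}\setminus K$. Write $\norm{f}^2=\int_{\{\psi\ge0\}}e^{\sigma\psi}|f|^2\,dV$.

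Apply Proposition \ref{prop_energy} to $\bar\varphi$, with $s<\min_K\varphi$. By \eqref{eq_phi},
\[
\norm{d\bar\varphi}^2\le C\sigma^{-2}\norm{E}^2.
\]
For $s\in\varphi(K)$, apply it also to $w(z)=\bar v(z,\varphi(z)-s)$. By \eqref{chain} and \eqref{eq_v} we have $\Box_gw=O(E)$ in $Q_s$. On $\{\varphi=s\}$ we have $w=\bar a$, and $Zw=Z\bar a$ because $Z\varphi=0$. Integrating the estimate over $s\in\varphi(K)$ gives
\[
\norm{\bar a}^2+\norm{Z\bar a}^2\le C\sigma^{-1}\norm{E}^2.
\]
Summing over $\omega$, we obtain $\norm{E}^2\le C\sigma^{-1}\norm{E}^2$ with $C$ independent of $\sigma$. Thus $E=0$ in the neighborhood $\{\psi>0\}$ of $p$.

\emph{Step 3: the conformal factor.} By Step 1, $P=0$ near $p$. In particular $g=\kappa^{-1}g'$, where $\kappa(p)=1$. For such metrics $Pu=-\frac{n-1}{2}g'(d\kappa,du)$ for all $u$. As $n\ge2$, it follows that $d\kappa=0$, and $\kappa=1$ near $p$.
\end{proof}

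It remains to pass from the local statement to the global one. We write down a candidate for the isometry first, so that no local maps have to be glued.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $D=(-\infty,T]\times\overline B$. Choose a future-directed $g$-timelike vector field $X$ with $X=\p_t$ outside $M$, and let $\gamma_z$ be the $g$-geodesic with $\dot\gamma_z(0)=X(z)$. For large $r$ it is a straight line in $\{t>T\}$. Let $\gamma'_z$ be the $g'$-geodesic that equals $\gamma_z$ for large $r$. Both are complete (Appendix \ref{app}), so we may define
\[
\Psi(z)=\gamma'_z(0).
\]
Then $\Psi:\R^{1+n}\to\R^{1+n}$ is smooth. Outside $D$ we have $\Psi=\id$, because both geodesics are vertical for $r\ge0$.

We claim that $\Psi^*g'=g$. Suppose not, and let $\tau$ be a temporal function for $g$ as in (A1). The support of $\Psi^*g'-g$ lies in $D\subset J^-(M)$, so by (A1) the function $\tau$ attains a maximum $c$ on this support, at some point $p\in D$. Put $p'=\Psi(p)$.

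On $\{\tau\ge c\}$ we have $\Psi^*g'=g$. Hence $d\Psi$ is invertible there, and $\Psi$ maps future-directed causal $g$-geodesics issuing from this set to $g'$-geodesics. It maps $\gamma_z|_{[0,\infty)}$ to $\gamma'_z|_{[0,\infty)}$, so it preserves the time orientation on this set.

\emph{Step 1: \eqref{span} holds at $p'$.} First, $p'\in D$. Otherwise the half-line $p'+r\p_t$, $r\ge0$, avoids $D$ and is a geodesic of both metrics. It is the image under $\Psi$ of a future-directed timelike $g$-geodesic $\gamma$ issuing from $p$. For large $r$ we have $\gamma(r)\notin D$, so $\gamma(r)=p'+r\p_t$. Uniqueness of geodesics gives $p=p'\notin D$, a contradiction.

If $p'\in M$, then \eqref{span} is our assumption. Otherwise $t(p')<-T$, so at $p'$ all directions are regular, $g'=\gm$ and $d\varphi'_\omega=d\ell_\omega$. By continuity these two equalities also hold at $(-T,0)\in M$ for the directions regular there. Hence \eqref{span} at $(-T,0)$ implies \eqref{span} at $p'$.

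\emph{Step 2: the fronts agree where $\tau\ge c$.} Let $\omega\in\Omega$. In $\{\tau>c\}$, both $U_s$ and $U'_s\circ\Psi$ solve the wave equation for $g$. By Proposition \ref{prop_future} they agree where $t>T$. Applying (A5) backwards from $\{t=T+1\}$, and then Proposition \ref{prop_waves}(b), we get
\begin{equation}\label{agree}
U_s=U'_s\circ\Psi,\qquad\varphi=\varphi'\circ\Psi\qquad\text{in }\{\tau>c\}.
\end{equation}

Suppose now that $\omega$ is $g'$-regular at $p'$. Let $\mu$ be the null $g$-geodesic from $p$ with $d\Psi\,\dot\mu(0)=-\nabla'\varphi'(p')$. Then $\Psi\circ\mu$ continues the leading ray at $p'$. By Proposition \ref{prop_waves}(a) and \eqref{agree}, $\varphi(\mu(r))=\varphi'(p')$ for small $r>0$. Since $\varphi$ is nondecreasing along $\mu$ and upper semicontinuous, $\varphi(p)$ has the same value. By Proposition \ref{prop_rays}, $\omega$ is $g$-regular at $p$.

For each such $\omega$, Proposition \ref{prop_waves}(a) provides fronts $(\varphi,v)$ near $p$ and $(\varphi',v')$ near $p'$. By \eqref{agree} and continuity,
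\[
\varphi(z)=\varphi'(\Psi(z)),\qquad v(z,\rho)=v'(\Psi(z),\rho)
\]
for $z$ near $p$ with $\tau(z)\ge c$ and small $\rho\ge0$.

\emph{Step 3: the metrics agree near $p$.} For these directions the covectors $d\varphi'_\omega(p')$ span the cotangent space. Otherwise their squares would lie in a subspace of codimension $n+1>1$, contrary to \eqref{span}. Choose $\omega_0,\dots,\omega_n$ giving a basis, and define near $p$
\[
\Phi=(\varphi'_{\omega_0},\dots,\varphi'_{\omega_n})^{-1}\circ(\varphi_{\omega_0},\dots,\varphi_{\omega_n}),
\]
using the local inverse at $p'$. By Step 2, $\Phi=\Psi$ where $\tau\ge c$, so $\Phi$ is a diffeomorphism near $p$. Proposition \ref{prop_local} applies to $g$ and $\Phi^*g'$, with the fronts of $g'$ pulled back by $\Phi$. Hence $\Phi^*g'=g$ in a neighborhood $O$ of $p$.

For $z$ close to $p$, the geodesic $\gamma_z$ enters $\{\tau>c\}$ before leaving $O$. The curve $\Phi\circ\gamma_z$, continued from there by $\Psi\circ\gamma_z$, is a $g'$-geodesic equal to $\gamma_z$ for large $r$. It is therefore $\gamma'_z$, and $\Phi(z)=\Psi(z)$. Thus $\Psi^*g'=g$ near $p$. This contradicts the choice of $p$ and proves the claim.

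On the connected set $\R^{1+n}\setminus M$, both $\Psi$ and $\id$ are local isometries into $(\R^{1+n},g')$, and they agree outside $D$. By (A3), $\Psi=\id$ outside $M$. So $\Psi$ is a proper local diffeomorphism of $\R^{1+n}$. It is therefore a covering map, and hence a diffeomorphism.
\end{proof}

\section{Leading rays}\label{sec_rays}

In this section we prove Proposition \ref{prop_rays}. Rays are straight in $\{t<-T\}$ and never return to this set. Hence a point $z$ of this set has the single preimage $z$ under $\Gamma$, which gives the last assertion of the proposition.

We also have the Gauss lemma
\begin{equation}\label{gauss}
g(d\Gamma\,\xi,d\Gamma\,N)=-d\ell(\xi),\qquad\xi\in\R^{1+n}.
\end{equation}
Indeed, it holds where $\Gamma=\id$, and the derivative of the left side along a ray is $\frac12\p_\xi\,g(d\Gamma\,N,d\Gamma\,N)=0$.

\begin{Lemma}\label{lem_leading}
Let $t_0<\min(t(z),-T)$ and $S=\{t=t_0\}$. Then
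\begin{equation}\label{max}
\varphi(z)=\max\{\ell(y):y\in S\cap J^-(z)\}.
\end{equation}
Any causal curve from a maximizer to $z$ is, up to parametrization, a segment of a ray that is leading at $z$. Along this segment $d\Gamma$ is invertible, except possibly at the endpoint over $z$.
\end{Lemma}

\begin{proof}
The set $S\cap J^-(z)$ is nonempty and compact, so the maximum $s$ exists. Every ray through $z$ meets this set, and so has delay at most $s$.

Let $Y=S\cap\{\ell=s\}$. Since $I^-(z)$ is open and $s$ is maximal, no timelike curve runs from $Y$ to $z$. By (A2), a causal curve from $y\in Y$ to $z$ is a null geodesic normal to $Y$, with no focal point before $z$. Its initial direction is $(1,\omega)$ or $(1,-\omega)$. The second case is impossible, because $y+\eps(1,-\omega)$ lies in the causal future of $y-2\eps(0,\omega)\in S$, where $\ell=s+2\eps$. So the curve is a ray with delay $s$, and \eqref{max} follows.

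By \eqref{gauss}, the kernel of $d\Gamma$ is tangent to $\{\ell=s\}$. On this hyperplane $\Gamma$ is a restriction of the normal exponential map of $Y$, since $\Gamma(y+rN)=\exp_y(rN)$ for $y\in Y$. Hence $d\Gamma$ is invertible at nonfocal points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rays}]
Monotonicity is clear from \eqref{max}. If $z_k\to z$, then by (A1) the corresponding maximizers have a subsequence converging to a point of $S\cap J^-(z)$. This gives upper semicontinuity.

Suppose that $z<z^+$ and $\varphi(z)=\varphi(z^+)$, and fix a causal curve from $z$ to $z^+$. Any ray that is leading at $z$, continued by this curve, runs from a maximizer for $z^+$ to $z^+$. By Lemma \ref{lem_leading} the resulting curve is an unbroken ray. The fixed curve therefore determines the leading ray at $z$. This ray passes through $z$ only once, and $d\Gamma$ is invertible there since $z$ precedes $z^+$.
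\end{proof}

\section{Plane waves}\label{sec_waves}

We now prove Propositions \ref{prop_waves} and \ref{prop_future}. By \eqref{max} and (A5),
\begin{equation}\label{support}
U_s=0\quad\text{in the open set }\{\varphi<s\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_waves}]
(a) We carry out the progressing wave construction in a tube around the leading ray. Causality will show that nothing outside the tube matters.

Let $s_0=\varphi(p)$, take $S=\{t=t_0\}$ as in Lemma \ref{lem_leading}, and let $\lambda$ be the segment of the leading ray from $S$ to $p$. On the corresponding line segment, $\Gamma$ is injective and $d\Gamma$ is invertible. So $\Gamma$ maps a thin open tube of segments parallel to $N$, each starting in $\{t<-T\}$, diffeomorphically onto a neighborhood $W$ of $\lambda$. Put $\phi=\ell\circ\Gamma^{-1}$ in $W$. Then $\phi\le\varphi$, and by \eqref{gauss} $-\nabla\phi$ is the velocity field of the rays in the tube. Choose $\chi\in C_c^\infty(W)$ with $\chi=1$ in an open set $W_1\supset\lambda$.

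We claim that, for $(z,s)$ near $(p,s_0)$,
\begin{equation}\label{tube}
J^-(z)\cap\{t\ge t_0\}\cap\{\varphi\ge s\}\subset W_1.
\end{equation}
For $(z,s)=(p,s_0)$, every point on the left lies on a causal curve from a maximizer to $p$, and hence on $\lambda$. The claim follows because these sets stay in a fixed compact set, the causal relation is closed, and $\varphi$ is upper semicontinuous.

Take $z$ near $p$ and $s=\phi(z)$. By \eqref{tube}, a leading ray from $S$ to $z$ lies in $W$. Along it $\phi$ is nondecreasing, with initial value $\varphi(z)$. Thus $\varphi=\phi$ near $p$. In particular $\varphi$ is smooth and locally constant along the rays of the tube, so $\omega$ is regular near $p$ by Proposition \ref{prop_rays}.

Let $L=2\nabla\phi+\Box_g\phi$ and $m=n+6$. Integrating along the rays in $W$, solve
\[
La_0=0,\qquad La_j=-\Box_ga_{j-1}\quad(1\le j\le m),
\]
with $a_0=1$ and $a_1=\dots=a_m=0$ where $t<-T$. The $a_j$ are smooth, and $a_0>0$. Let $h_j(\rho)=H(\rho)\rho^j/j!$ and
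\[
A_s=\chi\sum_{j=0}^ma_j\,h_j(\phi-s).
\]
As $\Box_g(a_jh_j(\phi-s))=h_j'(\phi-s)La_j+h_j(\phi-s)\Box_ga_j$, we have $\Box_gA_s=h_m(\phi-s)\Box_ga_m$ in $W_1$. Let $R_s$ be the forward solution of
\[
\Box_gR_s=-\chi\,h_m(\phi-s)\Box_ga_m.
\]
The source is $C^{m-1}$ in $(z,s)$ and supported in $\supp\chi$. By (A4) and Sobolev embedding, $R_s(z)$ is $C^2$ in $(z,s)$. The source vanishes in the past sets $\{t<-T\}$ and $\{\varphi<s\}$, and hence so does $R_s$.

The difference $U_s-A_s-R_s$ vanishes in $\{\varphi<s\}$. It also solves the wave equation in $W_1$, and vanishes in $W_1\cap\{t<-T\}$. By \eqref{tube} and (A5), it vanishes for $(z,s)$ near $(p,s_0)$. This is the required representation, with
\[
v(z,\rho)=\sum_{j=0}^ma_j(z)\frac{\rho^j}{j!}+R_{\varphi(z)-\rho}(z).
\]
By continuity $R_{\varphi(z)}(z)=0$, so $v(\,\cdot\,,0)=a_0$. The first equation in \eqref{front} follows from $\Box_gU_s=0$ and \eqref{chain}.

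(b) By \eqref{support} it is enough to show that $z\in\supp U_s$ for $s=\varphi(z)$. At the points preceding $z$ on a leading ray we have $\varphi=s$, so $\omega$ is regular there by Proposition \ref{prop_rays}. By (a) these points lie in $\supp U_s$, which is closed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_future}]
For $|s|>T+1$ the function $H(\ell-s)$ is constant near $M$, so it equals both $U_s$ and $U'_s$. For $f\in C_c^\infty(\R)$, the smooth function $V=\int f(s)(U_s-U'_s)\,ds$ therefore vanishes on $(-T-2,T+2)\times\p B$. It also vanishes for $t\le-T$ and solves the Minkowski wave equation outside $M$, so it has compact support in $x$. Conservation of energy in $\{|x|\ge1\}$ shows that $V=0$ for $|x|\ge1$ and $t\le T+2$.

In the strip $T\le t\le T+2$, consider the Radon transform $F(t,q)=\int_{x\cdot\theta=q}V(t,x)\,dx$, where $\theta\in S^{n-1}$. It satisfies $F_{tt}=F_{qq}$ and vanishes for $|q|\ge1$. The functions $F_t\pm F_q$ are constant on the lines $q\pm t=\mathrm{const}$, and each such line meets $\{|q|\ge1\}$ within the strip. Thus $F=0$ for all $\theta$. It follows that $V=0$ in the strip, and hence for all $t\ge T$. Since $f$ is arbitrary and the waves depend continuously on $s$, the claim follows.
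\end{proof}

\section{Energy estimate with temporal weight}\label{sec_energy}

\begin{proof}[Proof of Proposition \ref{prop_energy}]
Consider the energy current
\[
J=g(d\psi,dw)\nabla w-\tfrac12\big(g(dw,dw)+w^2\big)\nabla\psi.
\]
The terms containing the Hessian of $w$ cancel in its divergence, leaving
\[
\dv_gJ=g(d\psi,dw)\,\Box_gw+O(w^2+|dw|^2).
\]
At a given point choose an orthonormal frame with $\nabla\psi=-\alpha e_0$ and $Z=-\beta(e_0+e_1)$, where $\alpha,\beta>0$. Writing $w_j=e_jw$, we have
\[
d\psi(J)=\frac{\alpha^2}{2}\Big(w^2+\sum_{j\ge0}w_j^2\Big),\qquad
d\varphi(J)=\frac{\alpha\beta}{2}\Big(w^2+(w_0+w_1)^2+\sum_{j\ge2}w_j^2\Big).
\]
On $K$ these are bounded below by positive multiples of $w^2+|dw|^2$ and $w^2+(Zw)^2$, respectively.

The hypersurfaces $\{\psi=0\}$ and $\{\varphi=s\}$ are transversal. Apply the divergence theorem to $e^{\sigma\psi}J$ in $Q_s$. The term on $\{\psi=0\}$ can be dropped because $d\psi(J)\ge0$, and we get
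\[
\sigma\int_{Q_s}e^{\sigma\psi}d\psi(J)\,dV+\int_{Q_s\cap\{\varphi=s\}}e^{\sigma\psi}d\varphi(J)\,dS\le\int_{Q_s}e^{\sigma\psi}|\dv_gJ|\,dV.
\]
Now use $2|dw||\Box_gw|\le\eta\sigma|dw|^2+(\eta\sigma)^{-1}(\Box_gw)^2$ with a small fixed $\eta>0$. For large $\sigma$, the terms in $w^2$ and $|dw|^2$ are absorbed on the left.
\end{proof}

\section{Proof of Proposition \ref{prop_directions} and Theorem \ref{thm_cauchy}}\label{sec_final}

\begin{proof}[Proof of Proposition \ref{prop_directions}]
We drop the primes.

(a) Fix $p\in M$. We first show that almost every $\omega$ is regular at $p$. Fix $t_0<-T$. The function $\omega\mapsto\max\{-x\cdot\omega:(t_0,x)\in J^-(p)\}$ is convex and positively homogeneous on $\R^n$, so it is differentiable at almost every $\omega\in S^{n-1}$. At such $\omega$ every maximizer $x$ equals minus the gradient. By Lemma \ref{lem_leading}, the leading ray at $p$ is then unique.

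Every future-directed null geodesic is straight in $\{t<-T\}$, so after rescaling it is a ray for exactly one $\omega$. Hence the map sending $(\omega,y)$ to the direction of the ray at $\Gamma_\omega(y)$ is a diffeomorphism from $S^{n-1}\times\R^{1+n}$ onto the bundle of future null directions. It identifies
\[
\mathcal N=\{(\omega,y):\Gamma_\omega(y)=p\}
\]
with the $(n-1)$-sphere of null directions at $p$. Let $\pi:\mathcal N\to S^{n-1}$ be the projection. If $(\omega,y)\in\mathcal N$ and $d\Gamma_\omega(y)\xi=0$ with $\xi\ne0$, then $(0,\xi)$ is tangent to $\mathcal N$ and lies in the kernel of $d\pi$. So $\omega$ is a critical value of $\pi$. By Sard's theorem, almost every $\omega$ is regular at $p$.

Let $b$ be a trace-free quadratic form on $T_p^*\R^{1+n}$ that vanishes on $d\varphi_\omega(p)$ for every regular $\omega$. Identifying vectors and covectors by $g$, let $\mathcal N_0\subset\mathcal N$ be the set of null directions on which $b$ vanishes. Then $\pi(\mathcal N_0)$ has full measure, so $\mathcal N_0$ has positive measure. As $\mathcal N_0$ is the zero set of an analytic function on a connected sphere, $b$ vanishes on the whole null cone. Thus $b$ is a multiple of $g^{-1}$, and being trace free it is zero.

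By duality, finitely many regular directions give \eqref{span} at $p$. By Proposition \ref{prop_waves}(a) the same directions give \eqref{span} near $p$. Compactness of $M$ finishes the proof.

(b) Choose a convex open set $W$ with $M\subset W\subset\Gamma(\mathcal U)$. Rays are straight outside $M$, so a ray that leaves $W$ does not return. For the same reason, a ray meets $W$ if and only if its incoming straight line does. Thus the open set $\Gamma^{-1}(W)$ meets each line parallel to $N$ in an interval, and its projection along $N$ is convex. It is therefore connected.

The subset $\mathcal U\cap\Gamma^{-1}(W)$ is nonempty and open. It is also relatively closed, being defined by $y=(\Gamma|_{\mathcal U})^{-1}(\Gamma(y))$. Hence $\Gamma^{-1}(W)\subset\mathcal U$. Each point of $W$ thus has exactly one preimage under $\Gamma$, and $d\Gamma$ is invertible there. Both assertions follow.
\end{proof}

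\begin{proof}[Proof of Theorem \ref{thm_cauchy}]
After a dilation and a constant rescaling of the metrics, we may assume that $M_0$ lies in the interior of $M$. Let $\omega\in S^{n-1}$, $f\in C_c^\infty(\R)$ and $u=\int f(s)U_{\omega,s}\,ds$. By assumption there is $u'\in C^\infty(M_0)$ with $\Box_{g'}u'=0$ and the same Cauchy data as $u$.

The function equal to $u'$ in $M_0$ and to $u$ outside is $C^1$ and piecewise smooth, so it solves the wave equation for $g'$ in $\R^{1+n}$. It agrees with $\int f(s)U'_{\omega,s}\,ds$ for $t<-T$, and hence everywhere by (A5). Therefore $U_{\omega,s}=U'_{\omega,s}$ outside $M_0$ for all $\omega$ and $s$.

Taking $\Omega$ from Proposition \ref{prop_directions}(a) and applying Theorem \ref{thm_main}, we obtain a diffeomorphism $\Psi$ with $g=\Psi^*g'$ and $\Psi=\id$ outside $M$. Since $\R^{1+n}\setminus M_0$ is connected, (A3) gives $\Psi=\id$ outside $M_0$.
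\end{proof}

\appendix

\section{Facts on globally hyperbolic spacetimes}\label{app}

Let $g$ be globally hyperbolic, and let $S$ be a smooth spacelike Cauchy surface. We use the notation $I^\pm$, $J^\pm$ of \cite{ON83}. The following facts also hold with time reversed.

\begin{enumerate}
\item[(A1)] There is a smooth function $\tau$ with past-directed timelike gradient that takes all real values on every inextendible causal curve \cite{BS05}. The causal relation is closed, and $J^-(K)\cap J^+(S)$ is compact for compact $K$ \cite[Chapter 14]{ON83}, \cite[Appendix A.5]{BGP07}.

\item[(A2)] Let $Y$ be a spacelike submanifold. If no timelike curve runs from $Y$ to $z$, then every causal curve from $Y$ to $z$ is, up to parametrization, a null geodesic normal to $Y$ with no focal point before $z$. Focal points correspond to critical points of the normal exponential map \cite[Theorem 10.51, Proposition 10.30]{ON83}.

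\item[(A3)] Two local isometries from a connected Lorentzian manifold into another coincide if they agree on a nonempty open set \cite[Proposition 3.62]{ON83}.

\item[(A4)] There is a continuous forward solution operator $G:\mathcal E'\to\mathcal D'$ with $\Box_gGf=f$ and $\supp Gf\subset J^+(\supp f)$. It is continuous from $H^k_{\mathrm{comp}}$ to $H^k_{\mathrm{loc}}$ for all integers $k\ge0$ \cite[Chapter 3]{BGP07}, \cite[Section 23.2]{Hor}.

\item[(A5)] Let $z\in J^+(S)$. A distribution that solves $\Box_gu=0$ near $J^-(z)\cap J^+(S)$ and vanishes near $J^-(z)\cap S$ vanishes near $z$ \cite[Chapter 3]{BGP07}.
\end{enumerate}

Suppose that $g$ also satisfies \eqref{as1}. Since $\tau$ is bounded on $M$, both ends of an inextendible causal curve lie outside $M$, and so $t\to\pm\infty$ along them. For $|t_0|>T$, a future-directed causal curve can cross $\{t=t_0\}$ only upwards. These planes are therefore Cauchy surfaces. Causal geodesics are straight at both ends, and hence complete.

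Since $\Box_gH(\ell-s)$ is supported in $M$, the plane wave is given by
\[
U_s=H(\ell-s)-G\,\Box_gH(\ell-s),
\]
and it is unique by (A5). This formula shows that $U_s$ depends continuously on $s$, and that $\int f(s)U_s\,ds$ is smooth for $f\in C_c^\infty(\R)$. The cylinder $\R\times\p B$ is noncharacteristic, so the traces of $U_s$ on it exist and commute with integration in $s$ \cite[Theorems 8.2.4 and 8.3.1]{Hor}.

Finally, if $g$ is close enough to $\gm$ in $C^0(\R^{1+n})$, then causal vectors satisfy $|\dot x|\le2|\dot t|$. Inextendible causal curves are then graphs over the whole $t$-axis. So $\{t=0\}$ is a Cauchy surface, and $g$ is globally hyperbolic \cite[Corollary 14.39]{ON83}.

\end{document}
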